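\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\newtheorem{Question}{Question}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title{Grothendieck pairs and thin groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct thin groups with Kazhdan's property (T). They are fibre products inside $L\times L$, where $L$ is any cocompact lattice in $\Sp(q,1)$, $q\ge 3$, or in $F_4^{-20}$. In the latter case we obtain non-trivial Grothendieck pairs of linear Kazhdan groups. The proof combines a Dehn filling theorem for group algebras with a rigidity argument for approximate representations of Steinberg groups.
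\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be an arithmetic lattice in a semisimple Lie group. A finitely generated subgroup of $\Gamma$ is called {\bf thin} if it is Zariski dense and of infinite index (see \cite{Sa14}). An inclusion $\Lambda\hookrightarrow\Gamma$ of finitely generated residually finite groups is a {\bf Grothendieck pair} if it becomes an isomorphism after profinite completion. The pair is {\bf non-trivial} if $\Lambda\ne\Gamma$.

Grothendieck \cite{Gr70} proved that the two groups in such a pair have the same finite dimensional representations. Jaikin-Zapirain and Lubotzky \cite{JL25} gave a new account of this theorem and proposed to study which properties the two groups share. Platonov and Tavgen' \cite{PT86} found non-trivial pairs by means of the {\bf fibre product}
$$\Gamma\times_Q\Gamma=\{(g,h)\in\Gamma\times\Gamma\colon \pi(g)=\pi(h)\}$$
of an epimorphism $\pi:\Gamma\to Q$. Finitely presented pairs are due to Bridson and Grunewald \cite{BG04}. Bass and Lubotzky \cite{BL00} applied the construction to lattices in $F_4^{-20}$ and obtained thin groups that are super-rigid.

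Thus rigidity of finite dimensional representations does not force a Zariski dense subgroup to be a lattice. One may still hope that property (T), which concerns all unitary representations, does. To our knowledge no thin group with property (T) was known. We show that such groups exist.

\begin{teo}\label{thin}
Let $L$ be a cocompact lattice in $\Sp(q,1)$, $q\ge3$, or in $F_4^{-20}$. Then $L\times L$ contains a thin subgroup with property {\rm (T)}.
\end{teo}

In particular, a Zariski dense discrete Kazhdan subgroup of a semisimple Lie group can have infinite covolume. The ambient group here has two simple factors, and we do not settle the case of a simple one. For $F_4^{-20}$ we can have super-rigidity at the same time.

\begin{teo}\label{pair}
Let $L$ be a cocompact lattice in $F_4^{-20}$. There is a non-trivial Grothendieck pair $\Lambda\hookrightarrow\Gamma_0$ such that $\Gamma_0$ has finite index in $L\times L$ and $\Lambda$ has property {\rm (T)}.
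\end{teo}

By Grothendieck's theorem every finite dimensional representation of this $\Lambda$ extends uniquely to the lattice $\Gamma_0$. Both results are consequences of the following one.

\begin{teo}\label{main}
Let $G$ be a torsion-free hyperbolic group with property {\rm (T)}. Assume that $G$ has a proper infinite malnormal quasiconvex subgroup $D$ which is residually finite and has property {\rm (T)}. Then some subgroup $\Gamma$ of finite index in $G$ has an infinite finitely presented quotient $Q$, without non-trivial finite quotients, such that $\Gamma\times_Q\Gamma$ has property {\rm (T)}.
\end{teo}

Fibre products with property (T) also arise from the Rips construction of Ollivier and Wise \cite{OW07}. There the hyperbolic group is built from $Q$ and is not known to be linear. In our situation the hyperbolic group is given, and $Q$ has to be found.

We take for $Q$ a central quotient of a Steinberg group over a non-commutative ring. To map $\Gamma$ onto such a group we impose relations on its group algebra. This rests on an analogue for algebras of the Dehn filling theorem of Osin \cite{Os07} and Groves and Manning \cite{GM08}, proved in Section \ref{filling}. A different small cancellation theory for rings was developed in \cite{AKPR23}. The quotient is constructed in Section \ref{quotients}.

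Property (T) for $\Gamma\times_Q\Gamma$ means, roughly, that a representation of $\Gamma$ which almost factors through $Q$, in the norm defined by a trace, does factor through $Q$. In Section \ref{characters} we prove a statement of this kind for a subgroup of $D$ which maps onto a corner of $Q$. In Section \ref{kazhdan} we glue the corners together. An essential input is the theorem of Ershov and Jaikin-Zapirain \cite{EJ10} that Steinberg groups have property (T). Theorems \ref{thin} and \ref{pair} are deduced in Section \ref{lattices}. Our general reference for property (T) is \cite{BHV08}.

\section{Preliminaries on Steinberg groups}

In Sections 2--\ref{quotients} algebras are associative and unital, over the field $\F$ with two elements. For an algebra $R$ and a finite set $I$ with $|I|\ge3$, the {\bf Steinberg group} $\St_I(R)$ has generators $x_{ij}(r)$, where $i\ne j\in I$ and $r\in R$, and relations
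$$x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad [x_{ij}(r),x_{jk}(s)]=x_{ik}(rs)\quad (i\ne k),$$
$$[x_{ij}(r),x_{kl}(s)]=1\quad (j\ne k,\ i\ne l).$$
We write $\St_n(R)$ if $I=\{1,\dots,n\}$. This group maps onto the elementary group $\E_n(R)$, with kernel $K_2(n,R)$. We use the following facts.
\begin{enumerate}
\item[(S1)] If $R$ is finitely generated, then $\St_n(R)$ has property (T) \cite{EJ10}.
\item[(S2)] If $R$ is finitely presented and $n\ge4$, then $\St_n(R)$ is finitely presented \cite{KM99}.
\item[(S3)] For $n\ge5$, the group $\St_n(R)$ is perfect and all its central extensions split. Moreover $\St_n(\F)=\SL_n(\F)$, and permutation matrices conjugate the $x_{ij}(r)$ by permuting the indices. The subgroup generated by the $x_{ij}(r)$ with $i<j$ embeds in $\E_n(R)$ \cite[\S\S5, 9]{Mi71}.
\end{enumerate}

We call $R$ {\bf properly infinite} if it has elements with $x_iy_j=\delta_{ij}$ for $i,j=1,2$. Such an algebra has no non-zero finite module.

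\begin{lem}\label{orth}
Let $R$ be finitely generated and properly infinite.
\begin{enumerate}
\item $\St_n(R)$ has no non-trivial finite quotients and no non-trivial finite dimensional representations.
\item Let $|I|,|I'|\ge3$ and $I\cap I'\neq\emptyset$. In a unitary representation of $\St_{I\cup I'}(R)$, denote by $p_I$ the projection onto the vectors fixed by $\St_I(R)$. Then $p_Ip_{I'}=p_{I\cup I'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $r$ for which $x_{ij}(r)$ dies in a given finite quotient form an ideal of finite index, which must be $R$. Finitely generated linear groups are residually finite, so the second assertion follows.

(2) Let $\xi=p_{I'}\xi$, $k\in I\cap I'$ and $j\in I'\setminus I$. The $x_{ij}(r)$ with $i\in I$ generate a subgroup $V\cong R^I$ normalized by $\St_I(R)$. Let $\eta$ be the component of $p_I\xi$ orthogonal to the $V$-fixed vectors. It is fixed by $\St_I(R)$. So its spectral measure $\mu$ is a finite invariant measure on the set of non-zero characters $(\chi_i)_{i\in I}$ of $V$.

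For $i\in I\setminus\{k\}$, the element $x_{ik}(r)$ adds $\chi_i(r\,\cdot)$ to $\chi_k$ and fixes the other coordinates. If $\chi_i\ne0$, the characters $\chi_i(r\,\cdot)$ form a non-zero, hence infinite, module. Thus the set $\{\chi_k=0,\ \chi_i\ne0\}$ meets only infinite orbits of $x_{ik}(R)$, each in one point, and so it is $\mu$-null. Hence $\mu\{\chi_k=0\}=0$. The spectral measure of $\xi$ is carried by $\{\chi_k=0\}$, so $\|\eta\|^2=\langle\xi,\eta\rangle=0$.

Therefore $p_I\xi$ is fixed by $V$, and symmetrically by the $x_{ji}(r)$, $i\in I$. As $j$ varies, these elements and $\St_I(R)$ generate $\St_{I\cup I'}(R)$.
\end{proof}

We say that $R\ne0$ {\bf has generic vectors} if for every $n$ and all non-zero rows $r_1,\dots,r_k\in R^n$ there is a column $y\in R^n$ such that every $r_jy$ is left invertible. The next lemma is a general position argument of the kind that is usual in $K$-theory (compare \cite{vdK77}).

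\begin{lem}\label{generic}
Let $R$ have generic vectors and let $n\ge5$. Then $\E_n(R)$ is normal in $\GL_n(R)$ with abelian quotient, and $K_2(n,R)$ is central in $\St_n(R)$.
\end{lem}

\begin{proof}
Put $\row(a)=\prod_{j<n}x_{nj}(a_j)$ and $\col(v)=\prod_{i<n}x_{in}(v_i)$. These elements generate $\St_n(R)$. Conjugation by $g\in\St_{n-1}(R)$ sends them to $\row(ag^{-1})$ and $\col(gv)$. Call a column $y=(v,y_n)$ generic if all its entries are left invertible. In this case there is a row $a$ with $av=1+y_n$, and then $\row(a)\col(v)e_n=y$.

Given $g\in\GL_n(R)$, choose $y$ with $y$ and $gy$ generic. Both lie in $\E_ne_n$, so $g\in\E_n\GL_{n-1}\E_n$. Since $\GL_{n-1}$ normalizes $\E_n$, the subgroup $\E_n$ is normal and $\GL_n=\E_n\GL_{n-1}$. This argument with matrices works for all $n\ge2$, so $\GL_n=\E_n\GL_1$. By Whitehead's lemma the quotient is abelian.

Let $\Pi\le\St_n(R)$ be generated by the $x_{ij}(r)$ with $j\ne n$. For generic $y$ put $t(y)=\row(a)\col(v)\Pi$. To see that this coset does not depend on $a$, we must show that $\row(b)$ fixes $\col(v)\Pi$ when $bv=0$. As $v_1$ is left invertible, $b$ is a sum of rows that kill $v$ and have at most two non-zero entries. So we may assume that $b_k=0$ for some $k<n$.

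Let $B$ be the group of the elements $\prod_{j\ne k,n}x_{kj}(rb_j)$, $r\in R$, and let $v'$ be $v$ with its $k$th entry replaced by $0$. Both $B$ and $x_{nk}(1)$ fix $\col(v')\Pi$. Hence so does $\row(b)\in[x_{nk}(1),B]$. Now $\col(v)=x_{kn}(v_k)\col(v')$, and $x_{kn}(v_k)$ conjugates $\row(b)$ into $\row(b)B$. Thus $t(y)$ is well defined.

If $g=x_{ij}(r)$ and $y$, $gy$ are generic, then $gt(y)=t(gy)$. For $j\ne n$ this is immediate. For $j=n$, choose $a$ supported at one index $k\ne i$. Then $g\row(a)=\row(a)g\,x_{ik}(r')$ for some $r'$. So $gt(y)=\row(a)\col(v'')\Pi$ for some $v''$, and evaluating at $e_n$ shows that this is $t(gy)$.

Finally, write $\kappa\in K_2(n,R)$ as a product of generators $g_l\cdots g_1$, and choose $y$ such that all $g_j\cdots g_1y$, $0\le j\le l$, are generic. Then $\kappa$ fixes $t(y)$, so a conjugate of $\kappa$ lies in $\Pi\cap K_2(n,R)$. An element of this group comes from $K_2(n-1,R)$. It commutes with all $\row(a)$ and $\col(v)$, and so is central.
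\end{proof}

\section{Algebras with a free system}

We need a class of algebras on which new relations can be imposed without collapse. The following notion is a filtered variant of the strongly free sets of Anick \cite{An82}.

A {\bf free system} in an algebra $A$ consists of a non-empty family $W$ of elements of $A$, an infinite family $\Xi$ of elements called {\bf letters}, and a {\bf weight} $|\cdot|:W\sqcup\Xi\to\Z_{\ge0}$, subject to three conditions.
\begin{enumerate}
\item[(F1)] The {\bf words} $w_0\xi_1w_1\cdots\xi_kw_k$, with $k\ge0$, $w_i\in W$ and $\xi_i\in\Xi$, form a basis of $A$. The weight of a word is the sum of the weights of its factors. The weight $|a|$ of $a\in A$ is the largest weight of a word occurring in $a$, and $|0|=0$.
\item[(F2)] There is an integer $c$ such that $|ww'|\le|w|+|w'|+c$ for $w,w'\in W$.
\item[(F3)] Only finitely many letters have weight below any given bound.
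\end{enumerate}
It follows that $A\ne0$ and that $|ab|\le|a|+|b|+c$ for all $a,b\in A$. For example, $\F\langle t_1,t_2,t_3\rangle$ has a free system: the letters are the monomials $t_1t_2^it_3$, the family $W$ consists of the monomials containing no letter, and the weight is the degree.

\begin{lem}\label{adjust}
Let $A$ have a free system.
\begin{enumerate}
\item Given a finite linearly independent subset of $A$, we can arrange that it lies in $W$ and that its elements have weight $0$.
\item $\Mat_n(A)$ has a free system.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Remove from $\Xi$ the finitely many letters occurring in the subset, and replace $W$ by the family of all words in these letters. The subset now lies in the span of finitely many members of $W$. Lower their weights to $0$, which only changes $c$, and change the basis of their span.

(2) Take the $we_{ij}$, with weight $|w|$, as the new $W$. Divide $\Xi$ into sets of $n^2$ letters and arrange each set as a matrix. These matrices are the new letters, and each receives the least weight of its entries.
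\end{proof}

The proof of the next lemma is an easy case of the diamond lemma \cite{Be78}.

\begin{lem}\label{relations}
Let $A$ have a free system.
\begin{enumerate}
\item For $b_1,\dots,b_k\in A$ there are letters $\xi_j$ such that $A/(\xi_j-b_j\colon j\le k)$ has a free system.
\item For non-zero rows $r_1,\dots,r_k\in A^n$ there are $x_j\in A$ and a column $y\in A^n$ such that $A/(x_jr_jy-1\colon j\le k)$ has a free system.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) take distinct letters with $|\xi_j|>|b_j|+2c$. In (2) arrange that the entries of the $r_j$ lie in the span of $W$, and let the $x_j$ and the entries $y_i$ of $y$ be distinct letters of weight greater than $c$. Denote the relators by $\rho_j$.

Well-order $W$ and $\Xi$. Order the words by weight, then by number of letters, then lexicographically. Let $v_j$ be $\xi_j$ in case (1), and the largest string $x_jwy_i$ occurring in $\rho_j$ in case (2). For all words $p,q$, the element $p\rho_jq$ is $pv_jq$ plus smaller words. Two occurrences of the strings $v_j$ in a word never overlap.

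Call a word reduced if it contains no $v_j$. By triangularity, $A$ has a basis consisting of the reduced words and the elements $p\rho_jq$ with $p$ reduced. The latter span a right ideal $J$. For $a\in A$, the element $ap$ is a combination of reduced words modulo $J$, so $ap\rho_jq\in J$. Thus $J$ is the two-sided ideal generated by the $\rho_j$.

So the reduced words form a basis of $A/J$, and reduction does not increase weights. As the new $W$ take the reduced words in the finitely many chosen letters, and keep the other letters as the new $\Xi$.
\end{proof}

\begin{cor}\label{limit}
If $R$ is countable and $\Mat_n(R)$ has a free system, then some quotient of $R$ has generic vectors.
\end{cor}

\begin{proof}
Enumerate the finite tuples $(r_j)$ of rows of equal length over $R$, and treat them in turn. If all $r_j$ are non-zero in the current quotient $R'$, apply Lemma \ref{relations}(2) to the rows $r_je_{11}$ over $\Mat_n(R')$. The $(1,1)$-entries of the new relations provide the required column. The direct limit of these non-zero unital algebras is non-zero and has generic vectors.
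\end{proof}

\section{Dehn filling in group algebras}\label{filling}

In this section $G$ is a torsion-free hyperbolic group and $H$ is a proper non-trivial malnormal quasiconvex subgroup. We begin with a normal form for $G$, similar to the standard paths of \cite{BBFS19}.

By \cite[Theorem 7.11 and \S4]{Bo12}, $G/H$ is the vertex set of a connected, fine, hyperbolic $G$-graph with finitely many orbits of edges. Two distinct vertices have trivial common stabilizer. Put $\ell(g)=d(H,gH)$. The {\bf angle} between two edges at a vertex $c$ is the distance between their other endpoints in the graph with $c$ removed. Since the graph is fine, only finitely many edges make an angle below a given bound with a given edge.

We say that $c\ne x,y$ {\bf separates} $x$ and $y$ if it lies on every geodesic joining them. Since triangles are thin, there is $\theta$ with the following property: if geodesics from $c$ to $x$ and to $y$ make an angle greater than $\theta$, then $c$ separates $x$ and $y$. In particular, the set $S_c(x)$ of first edges of geodesics from $c$ to $x\ne c$ has angular diameter at most $\theta$.

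The pairs $(c,S_c(x))$ therefore fall into finitely many $G$-orbits, and these orbits are free. Assign to each pair, equivariantly, an element $\gamma_c(x)$ of the coset $c$. The {\bf turn} of $(x,y)$ at $c$ is
$$t_c(x,y)=\gamma_c(x)^{-1}\gamma_c(y)\in H.$$
Note that $t_c(x,y)t_c(y,z)=t_c(x,z)$. Fix a finite symmetric set $1\in\Sigma\subset H$ which contains $t_c(x,y)$ whenever an edge of $S_c(x)$ and an edge of $S_c(y)$ make an angle at most $\theta$. A turn is {\bf large} if it is not in $\Sigma$. If $t_c(x,y)$ is large, then $c$ separates $x$ and $y$.

Suppose that distinct vertices $c_0,\dots,c_k$ lie in this order on a geodesic, and that $c_1,\dots,c_{k-1}$ separate $c_0$ and $c_k$. Then $S_c(c_k)=S_c(c_i)$ for every $c\ne c_i$ on a geodesic from $c_{i-1}$ to $c_i$, and likewise in the other direction. Hence
\begin{equation}\label{local}
t_{c_i}(c_0,c_k)=t_{c_i}(c_{i-1},c_{i+1})\quad\text{and}\quad t_c(c_0,c_k)=t_c(c_{i-1},c_i)
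\end{equation}
for $c$ interior to a geodesic from $c_{i-1}$ to $c_i$. By induction on $k$, the hypothesis holds for any sequence of vertices in which consecutive terms are distinct and all turns $t_{c_i}(c_{i-1},c_{i+1})$ are large.

Let $U$ be the set of $u\in G\setminus H$ such that $(H,uH)$ has no large turn, $\gamma_H(uH)=1$ and $\gamma_{uH}(H)=u$.

\begin{pro}\label{normal}
Every $g\in G$ has a unique {\bf normal form}
$$g=h_0u_1h_1\cdots u_kh_k,\qquad k\ge0,\quad u_i\in U,\quad h_i\in H,\quad h_1,\dots,h_{k-1}\notin\Sigma.$$
\end{pro}

\begin{proof}
Disregard the last condition for a moment, and put $c_i=h_0u_1\cdots u_iH$. This is a bijection between the expressions for $g$ and the sequences $H=c_0,\dots,c_k=gH$ in which consecutive terms are distinct and have no large turn. Indeed, $u_i=\gamma_{c_{i-1}}(c_i)^{-1}\gamma_{c_i}(c_{i-1})$ and $h_i=t_{c_i}(c_{i-1},c_{i+1})$ for $0<i<k$. By \eqref{local}, exactly one such sequence has $h_1,\dots,h_{k-1}\notin\Sigma$, namely the one whose interior terms are the vertices where $(H,gH)$ has a large turn.
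\end{proof}

\begin{teo}\label{dehn}
Let $I$ be an ideal of $\F[H]$ with $I\cap\F[\Sigma]=0$. Write $A=\F[H]/I=\F[\Sigma]\oplus A'$, and let $B$ be the quotient of $\F[G]$ by the ideal generated by $I$. Then
$$B=A\oplus\bigoplus_{k\ge1,\ u_i\in U}Au_1A'u_2\cdots A'u_kA,$$
and each summand is isomorphic, by multiplication, to $A\otimes A'^{\otimes(k-1)}\otimes A$. The image of $g\in G$ involves only summands with $\sum\ell(u_i)\le\ell(g)$.
\end{teo}

\begin{proof}
Let $\nu(g)$ be the least number of angles greater than $\theta$ along a geodesic from $H$ to $gH$. The type of $g$ is the triple $(\ell(g),\nu(g),k)$, with $k$ as in the normal form. We order types lexicographically. For a normal form with $k\ge1$ we have $\ell(g)=\sum\ell(u_i)$ and $\nu(g)=\sum\nu(u_i)+k-1$. So the type depends only on $\mathbf u=(u_1,\dots,u_k)$.

We claim that if $h_i\in\Sigma$ for some $0<i<k$, then $h_0u_1\cdots u_kh_k$ has smaller type than $\mathbf u$. Join each $c_{j-1}$ to $c_j$ by a geodesic realizing $\nu(u_j)$. If the resulting path is not a geodesic, then $\ell$ drops. If it is a geodesic with an angle at most $\theta$ at some $c_j$, then $\nu$ drops. Otherwise $\nu$ does not increase and all interior $c_j$ separate $c_0$ and $c_k$. Then \eqref{local} shows that $k$ drops.

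By the claim, Proposition \ref{normal} and induction on types, for \emph{any} complement $C$ of $\F[\Sigma]$ in $\F[H]$ we have
$$\F[G]=\F[H]\oplus\bigoplus\F[H]u_1Cu_2\cdots Cu_k\F[H],$$
with summands isomorphic to tensor products. Moreover, $g$ involves only summands of type at most that of $g$.

Take $C=C'\oplus I$, where $C'$ is a lift of $A'$. Let $J$ be the span of those products in this decomposition which have a factor in $I$. If $r\in I$ and $x,y$ lie in two of the summands, then $xry\in J$, because $I$ is an ideal of $\F[H]$ contained in $C$. So $J$ is the ideal generated by $I$, and the theorem follows.
\end{proof}

\begin{teo}\label{system}
Assume, in addition, that $I\cap\F[\Sigma^6]=0$ and that $A$ has a free system. Then $B$ has a free system whose letters lie in $A$.
\end{teo}

\begin{proof}
By Lemma \ref{adjust} we may assume that $\Sigma^6\subset W$ and that its elements have weight $0$. Let $c$ be as in (F2), put $K=20c$, and let $A'$ be spanned by the words not in $\Sigma$. By Theorem \ref{dehn}, $B$ has the basis $a_0u_1a_1\cdots u_ka_k$, where the $a_i$ are words and $a_1,\dots,a_{k-1}\notin\Sigma$. Give such an element the length $\sum\ell(u_i)$ and the weight
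$$\sum|a_i|+K\sum\ell(u_i).$$
Keep the letters of $A$, and take as the new $W$ the basis elements with all $a_i\in W$. Then (F1) and (F3) hold. It remains to prove (F2).

A product $\wp=x_1t_1\cdots t_{n-1}x_n$ with $x_i\in U$, $\ell(x_i)=1$ and $t_i\in H$ describes an edge path of length $n$. Here $t_i$ is the turn at the $i$th vertex between its two neighbours. Up to translation every edge path arises in this way. We call $\wp$ {\bf tame} if all $t_i\in\Sigma^4$, and we allow the empty path $\wp=1$. Since $t_v(x,y)\in\Sigma$ whenever a geodesic from $x$ to $y$ misses $v$, we have the following facts.
\begin{enumerate}
\item[(a)] Every $u\in U$ lies in $\Sigma\wp\Sigma$, where $\wp$ has length $\ell(u)$ and turns in $\Sigma^3$.
\item[(b)] The normal form of a tame geodesic path has $h_0,h_k\in\Sigma$, and its other $h_i$ lie in $\Sigma^6\setminus\Sigma$.
\item[(c)] A tame path which is not a geodesic equals $\wp_1h\wp_2h'\wp_3$ in $G$, where $h,h'\in\Sigma^6$ and the $\wp_i$ are tame paths of smaller total length.
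\end{enumerate}
To check (c), take a minimal non-geodesic subpath $v_0,\dots,v_l$. If $v_0=v_l$, it is a backtrack and represents $1$. Otherwise replace it by a geodesic. By minimality, an interior vertex $v$ of this geodesic is none of the $v_i$. So $t_v(v_0,v_l)=t_v(v_0,v_1)t_v(v_1,v_l)\in\Sigma^2$, and the geodesic is tame. Also $t_{v_0}(v_1,v_l)\in\Sigma$, so the turn at $v_0$ changes by an element of $\Sigma^2$. The same holds at $v_l$.

Let $x=a_0u_1\cdots a_{p-1}u_p$ be a basis element with its last entry removed, and let $y$ be one with its first entry removed. Either may be empty. Their lengths and weights are defined as above.

\begin{claim}
For $a,a'\in A$, $s,s'\in\Sigma$ and a tame path $\wp$ of length $n$,
$$|x\,a\,s\wp s'\,a'\,y|\le|x|+|a|+Kn+|a'|+|y|+2c.$$
\end{claim}

\begin{proof}
We use induction on $\ell(x)+n+\ell(y)$ and, when this is fixed, on $\ell(x)+\ell(y)$. Note that the case $n=0$ says that multiplying two basis elements costs at most $2c$.

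Let $n=0$. Put $b=a(ss')a'$, so that $|b|\le|a|+|a'|+2c$. If $x$ or $y$ is empty, we are done. Otherwise the component of $b$ in $A'$ contributes basis elements of the allowed weight. It remains to treat $xey$ with $e\in\Sigma$. Let $u$ be the last factor of $x$ and $u'$ the first factor of $y$. By (a), $ueu'\in\Sigma\wp'\Sigma$ with $\wp'$ tame of length $\ell(u)+\ell(u')$. So the inductive hypothesis applies.

Let $\wp$ be a geodesic with $n\ge1$. By (b), the normal form of $s\wp s'$ begins with $h_0\in s\Sigma$ and ends with $h_k\in\Sigma s'$. Its other entries lie in $A'$ and have weight $0$. If $x$ is not empty, write $a$ as the sum of an element $a^+$ with $a^+h_0\in A'$ and of elements $e\in\Sigma h_0^{-1}$. Then $|e|=0$ and $|a^+|\le|a|$. If $x$ is empty, put $a^+=a$. Split $a'$ in the same way.

The term with $a^+$ and $a'^+$ is a sum of basis elements of the allowed weight. In a term with $e$, the last factor $u$ of $x$ can be moved into the path. Indeed $es\in\Sigma^2$, so by (a) $ues\wp\in\Sigma\wp'$ with $\wp'$ tame of length $\ell(u)+n$. Thus the inductive hypothesis applies. The remaining terms are symmetric.

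Finally, let $\wp$ not be a geodesic. By (c), our element is the product of the nine factors $xa$, $s$, $\wp_1$, $h$, $\wp_2$, $h'$, $\wp_3$, $s'$, $a'y$, whose total length is smaller. By the last assertion of Theorem \ref{dehn}, expanding partial products in the basis does not increase lengths. So, by induction, each of the three paths and each of the eight multiplications costs at most $2c$ extra. As the length has dropped, we have also gained $K=20c$.
\end{proof}

The case $n=0$ of the claim gives (F2).
\end{proof}

We also need a supply of subgroups to which these results apply.

\begin{lem}\label{freeproduct}
Let $\Phi$ be a proper non-trivial malnormal quasiconvex subgroup of $G$. Then there is $1\ne z\in G$ such that $\langle\Phi,z\rangle=\Phi*\langle z\rangle$ is proper, malnormal and quasiconvex.
\end{lem}

\begin{proof}
As $\Phi$ has infinite index, there is a maximal cyclic subgroup $C=\langle a\rangle$ whose conjugates meet $\Phi$ trivially \cite{Mi05}. We use the graph and the turns associated with $C$. A fixed neighbourhood of $\Phi$ meets the cosets of $C$ in sets of bounded diameter. So, by bounded coset penetration \cite{Fa98}, the entries from $C$ in the normal forms of the elements $f\in\Phi$ are bounded. In particular, $\ell(f)$ is comparable to the word length of $f$.

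Fix $1\ne f\in\Phi$, take $k$ large, and put $z=a^kfa^{10k}fa^{20k}fa^k$. A reduced word of $\Phi*\langle z\rangle$ expands as an alternating product of non-trivial elements of $\Phi$ and powers $a^j$ with $|j|\in\{k,2k,10k,20k\}$. At the vertex corresponding to $a^j$ the turn is $a^{j+O(1)}$, which is large. So these vertices lie in order on a geodesic, and by \eqref{local} all other turns are bounded independently of $k$. Hence $H=\langle\Phi,z\rangle$ is the free product, is undistorted, and does not contain $a$.

For $1\ne g\in H$ and a vertex $v$, consider $t_v(g^{-l}o,g^lo)$ for large $l$. Up to a uniformly bounded error it does not depend on the base vertex $o$. If $g$ is conjugate in $H$ into $\Phi$, all these turns are bounded. Otherwise, among the vertices where the exponent exceeds $k/2$ in absolute value, there are consecutive ones with exponents about $\pm10k$ and $\pm20k$. Every such pair comes from a single occurrence of $z^{\pm1}$, so all such pairs lie in one $H$-orbit, independent of $g$.

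Now let $x\in G$ and $xgx^{-1}\in H$. In the first case $xgx^{-1}$ is also conjugate in $H$ into $\Phi$, and malnormality of $\Phi$ gives $x\in H$. In the second case $x$ maps a pair of distinct vertices to an $H$-translate of it, and again $x\in H$.
\end{proof}

\section{Steinberg quotients of hyperbolic groups}\label{quotients}

The aim of this section is the following result.

\begin{teo}\label{quotient}
Let $G$ and $D$ be as in Theorem \ref{main}. There are subgroups of finite index $\Gamma\le G$ and $\Delta\le D\cap\Gamma$, integers $m\ge9$, $d\ge3$ and $n=dm$, a finitely presented properly infinite algebra $R\ne0$, a finitely generated central subgroup $Z$ of $\St_n(R)$ and an epimorphism $\pi:\Gamma\to Q=\St_n(R)/Z$ such that
\begin{enumerate}
\item $\pi(\Delta)$ is the image of $\St_m(R)$, and
\item the central extension $\widetilde\Gamma=\Gamma\times_Q\St_n(R)$ of $\Gamma$ has property {\rm (T)}.
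\end{enumerate}
\end{teo}

Call a pair $(R,m)$ {\bf admissible} if $m\ge3$, the algebra $R$ is finitely generated and properly infinite, and $\Mat_m(R)$ has a free system.

\begin{pro}\label{extension}
Let $\Phi$ be a proper non-trivial malnormal quasiconvex residually finite subgroup of a torsion-free hyperbolic group $G$. Let $(R,m)$ be admissible, and let $\phi:\Phi\to\GL_m(R)$ be a homomorphism whose image contains $\E_m(R)$. Then there are $d\ge3$, a quotient $R'$ of $R$ with $(R',dm)$ admissible, and a homomorphism $G\to\GL_{dm}(R')$ whose image contains $\E_{dm}(R')$ and which agrees with $\phi\oplus1$ on a subgroup of finite index in $\Phi$.
\end{pro}

\begin{proof}
Let $H=\Phi*\langle z\rangle$ be given by Lemma \ref{freeproduct}, and let $\Sigma\subset H$ be as in Section \ref{filling}. Write the elements of $\Sigma^6$ as words in $\Phi\cup\{z^{\pm1}\}$, and let $\Sigma'$ be the finite set of their suffixes. Choose a non-trivial finite quotient $\overline H$ of $H$ in which $\Sigma'$ embeds. Put $I=\{1,\dots,m\}$, $\Omega=I\sqcup(\overline H\times I)$ and $d=|\overline H|+1$.

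We define a homomorphism $H\to\GL_\Omega(R)$. The group $\Phi$ acts by $\phi$ on the coordinates in $I$ and by left translation on the others. The element $z$ acts by a permutation of $\Omega$ with a single cycle, which sends $1$ to $2$ in $I$, and $(\overline h,i)$ to $(\overline{zh},i)$ whenever $h,zh\in\Sigma'$. It exists because the prescribed partial permutation has no cycles.

Each $h\in\Sigma'$ sends the basis vector $(\overline 1,1)$ to $(\overline h,1)$. So $\F[\Sigma^6]$ embeds in $A=\Mat_{dm}(R)$. The kernel of $\Phi\to\overline H$ acts by $\phi\oplus1$, and its image contains $\E_I(R)$ by Lemma \ref{orth}(1). The conjugates of $\E_I(R)$ by the powers of $z$ generate $\E_{dm}(R)$. In particular $\F[H]\to A$ is onto.

By Lemma \ref{adjust}(2), $A$ has a free system. By Theorem \ref{system}, the corresponding quotient $B$ of $\F[G]$ has a free system with letters in $A$. Apply Lemma \ref{relations}(1), taking for the $b_j$ a finite symmetric generating set of $G$. The resulting algebra has a free system, and $A$ maps onto it. So it is $\Mat_{dm}(R')$ for a quotient $R'$ of $R$.
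\end{proof}

\begin{proof}[Proof of Theorem \ref{quotient}]
By Lemmas \ref{adjust}(2) and \ref{relations}(2), $\Mat_3(\F\langle t_1,t_2,t_3\rangle)$ has a quotient $\Mat_3(R_0)$ with a free system and with elements satisfying $xe_{11}y=1$. Then $x_{i1}y_{1j}=\delta_{ij}$, so $(R_0,3)$ is admissible.

Starting with a maximal cyclic subgroup and using Lemma \ref{freeproduct} repeatedly, we find a proper malnormal quasiconvex free subgroup $\Phi$ of $D$ which maps onto $\E_3(R_0)$. Apply Proposition \ref{extension} first to $\Phi\le D$ and then to $D\le G$, and then apply Corollary \ref{limit}. We get $m\ge9$, $d\ge3$, $n=dm$, a finitely generated properly infinite algebra $R_\infty$ with generic vectors, and a homomorphism $G\to\GL_n(R_\infty)$. Its image contains $\E_n(R_\infty)$. A subgroup of finite index in $D$ has image between $\E_m(R_\infty)$ and $\GL_m(R_\infty)$.

Kazhdan groups have finite abelianization. So by Lemma \ref{generic} there are subgroups of finite index $G_1\le G$ and $D_1\le D\cap G_1$ with images exactly $\E_n(R_\infty)$ and $\E_m(R_\infty)$.

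Lift the images of finitely many generators of $G_1$ to $\St_n(R_\infty)$. Modulo the central subgroup $K_2(n,R_\infty)$, these lifts define an epimorphism which sends $D_1$ onto the image of $\St_m(R_\infty)$. As $G_1$ is finitely presented and the other groups are finitely generated, this is expressed by finitely many equations, involving finitely many central elements. Their centrality is also expressed by finitely many equations.

All these equations hold over some finitely presented properly infinite algebra $R$ which maps onto $R_\infty$. Thus we have an epimorphism $G_1\to\St_n(R)/Z_1$, with $Z_1$ central and finitely generated, which sends $D_1$ onto the image of $\St_m(R)$.

Let $G_2$ be the induced central extension of $G_1$ by $Z_1$. Put $\widetilde\Gamma=[G_2,G_2]$, $Z=Z_1\cap\widetilde\Gamma$, $\Gamma=[G_1,G_1]=\widetilde\Gamma/Z$ and $\Delta=[D_1,D_1]$. Since Steinberg groups are perfect, $\widetilde\Gamma$ maps onto $\St_n(R)$. The induced map $\pi:\Gamma\to\St_n(R)/Z$ satisfies (1), and $\widetilde\Gamma$ is the extension in (2).

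Choose $Z_2\le Z_1$ such that $Z_2\cap\widetilde\Gamma=1$ and $Z_2\widetilde\Gamma$ has finite index in $G_2$. Then $G_2/Z_2$ is a central extension of a Kazhdan group and has finite abelianization. Hence it has property (T) \cite[Theorem 1.7.11]{BHV08}. So does its subgroup of finite index $\widetilde\Gamma$.
\end{proof}

\section{Characters close to a Steinberg quotient}\label{characters}

In this section and the next we keep the notation of Theorem \ref{quotient}. Put $N=\ker\pi$. We identify $N$ with the kernel of $\widetilde\Gamma\to\St_n(R)$.

By (S2), the map $\St_m(R)\to\pi(\Delta)$ lifts to $\Delta/N_1$, where $N_1$ is the normal closure in $\Delta$ of a finite subset of $N\cap\Delta$. Put $N_2=[N_1,\Delta]$. By (S3), it lifts further to a homomorphism
\begin{equation}\label{corner}
\St_m(R)\to\Delta/N_2.
\end{equation}

A {\bf trace} on a group is a normalized, conjugation invariant, positive definite function. A {\bf character} is an extreme trace. Every trace on a countable group is an integral of characters.

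The {\bf mean} of a positive definite function $\varphi$ is the squared norm of the invariant component of its cyclic vector. It is the limit of the integrals of $\varphi$ against a fixed sequence of probability measures on the group, so it commutes with integration of families of functions. The mean of $|\varphi|^2$ vanishes if the representation of $\varphi$ has no non-zero finite dimensional subrepresentation.

The way in which property (T) gives uniform estimates below goes back to Connes \cite{Co80}. For its use on characters see \cite{LSV23}.

\begin{pro}\label{uniform}
Let $\tau_k$ be characters of $\Gamma$ which converge to $1$ pointwise on $N$. Then they converge to $1$ uniformly on $N_2$.
\end{pro}

\begin{proof}
It suffices to prove this along an arbitrary free ultrafilter, along which all limits will be taken. Let $\rho_k$ be the representation of $\tau_k$, and let $M_k$ be the finite factor that it generates. Let $(\mathcal M,\tau)$ be the tracial ultraproduct of the $M_k$. The $\rho_k$ induce a unitary representation of $Q$ in $\mathcal M$, and $Q$ acts on $\mathcal M$ by conjugation.

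Divide $\{1,\dots,n\}$ into $d$ blocks of size $m$. The matrices with scalar blocks form a subgroup $\GL_d(\F)$ of $\St_n(\F)$, which maps to $Q$. Let $\alpha_1:\Delta\to\Gamma$ be the inclusion. Let $\alpha_i$ be its conjugate by an element of $\Gamma$ lying over the transposition of the blocks $1$ and $i$.

The groups $H_i=\pi\alpha_i(\Delta)$ commute with each other, and $H_1$ and $\GL_d(\F)$ generate $Q$. The diagonal subgroup
$$H_0=\{\pi(\alpha_1(g)\cdots\alpha_d(g))\colon g\in\Delta\}$$
commutes with $\GL_d(\F)$. Indeed, an elementary generator of one and an elementary generator of the other are both upper triangular for a suitable ordering of the indices. So by (S3) the commutation can be checked on matrices.

Let $p_i$ be the projection of $L^2(\mathcal M)$ onto the $H_i$-fixed vectors. For $i\ge1$, let $\mathcal M_i$ be the ultraproduct of the algebras $\rho_k(\alpha_i\Delta)''$, and let $E_{i,k}$ be the conditional expectation of $M_k$ onto the relative commutant of $\rho_k(\alpha_i\Delta)$. As $\Delta$ has property (T), $p_i$ is the ultraproduct of the $E_{i,k}$. So the elements fixed by $H_i$ commute with $\mathcal M_i$. Consequently the $\mathcal M_i$ commute with each other, $p_i$ maps $\mathcal M_i$ into its centre, and
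\begin{equation}\label{product}
\tau(x_1\cdots x_d)=\tau\big((p_1x_1)\cdots(p_dx_d)\big)\qquad(x_i\in\mathcal M_i).
\end{equation}
Similarly, as $\Gamma$ has property (T), the only elements fixed by $Q$ are the scalars.

Let $(g_k)$ be an arbitrary sequence in $\Delta$. Put
$$u_i=(\rho_k\alpha_i(g_k))_k\in\mathcal M_i,\qquad z_i=p_iu_i,\qquad u=u_1\cdots u_d,\qquad\lambda=\tau(u).$$

\begin{claim}\label{c1}
The element $u$ is fixed by $\GL_d(\F)$.
\end{claim}

\begin{proof}
Define functions $\Delta\to M_k$ by $\varphi_{d,k}=\rho_k\alpha_d$ and
$$\varphi_{i,k}(g)=\rho_k\alpha_i(g)\,E_{i,k}(\varphi_{i+1,k}(g)).$$
Each is positive definite, being the product of a representation and a positive definite function with values in its commutant. Moreover $(\varphi_{1,k}(g_k))_k=u$.

Let $w\in\Gamma$ lie over an element of $\GL_d(\F)$. The scalar functions
$$g\mapsto\tau_k\big(\rho_k(w)^*\varphi_{1,k}(g)\rho_k(w)\varphi_{1,k}(g)^*\big)$$
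are normalized and positive definite on $\Delta$. They tend to $1$ pointwise, since $\pi(w)$ commutes with $H_0$. By property (T) they tend to $1$ uniformly. Evaluating at $g_k$ proves the claim.
\end{proof}

\begin{claim}\label{c2}
We have $z_1\cdots z_d=\lambda$.
\end{claim}

\begin{proof}
Let $x\in\mathcal M_i$ with $p_ix=0$, and let $y$ lie in the algebra generated by the other $\mathcal M_j$. We show that $p_0(xy)=0$. For $h\in H_0$,
$$|\langle h(xy),xy\rangle|\le\|y\|_\infty^2\,\|p_i(x^*h(x))\|_2.$$
The function $h\mapsto p_i(x^*h(x))$ is positive definite with values in the centre of $\mathcal M_i$. We regard it as a measurable family $\varphi_t$ of scalar positive definite functions.

The group $H_0$ acts on $\mathcal M_i$ as $H_i$ does. So the means of the $\varphi_t$ integrate to $\|p_ix\|_2^2=0$, and almost all of them vanish. By Lemma \ref{orth}(1), the mean of $|\varphi_t|^2$ then vanishes too. Hence $p_0(xy)=0$.

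It follows that $p_0u=z_1\cdots z_d$. This element is fixed by $H_1$. By Claim \ref{c1} it is also fixed by $\GL_d(\F)$. So it is a scalar, equal to $\tau(u)$.
\end{proof}

\begin{claim}\label{gap}
There is $\epsilon>0$, depending only on $d$, such that $|\lambda|=1$ or $|\lambda|\le1-\epsilon$.
\end{claim}

\begin{proof}
Assume that $\lambda\ne0$. Then the $z_i$ are invertible. Put
$$\eta=|\lambda|^{-2}-1,\qquad v_i=z_i^{-1}u_i-1,\qquad y=\lambda^{-1}u-1=\prod_i(1+v_i)-1.$$
We have $p_iv_i=0$. The elements $a_i=p_i(v_i^*v_i)=|z_i|^{-2}-1\ge0$ satisfy $\prod(1+a_i)=1+\eta$. By \eqref{product}, the products of the $v_i$ over distinct sets of indices are orthogonal. Therefore
$$\|y\|_2^2=\eta\qquad\text{and}\qquad\Big\|y-\sum v_i\Big\|_2^2=\tau\Big(\eta-\sum a_i\Big)\le\eta^2.$$

Let $\GL_3(\F)$ act on the first three blocks. It fixes $y'=y-\sum_{i>3}v_i$. The stabilizer of the idempotent $e_{11}$ commutes with $H_1$, so it fixes $v_1$. Thus the conjugates $v_e$ of $v_1$ are indexed by the $28$ idempotents $e\in\Mat_3(\F)$ of rank one. Each of the $28$ unordered bases of $\F^3$ gives three such idempotents $e,e',e''$ with sum $1$, and
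$$\|v_e+v_{e'}+v_{e''}-y'\|_2\le\eta.$$

The incidence matrix between idempotents and bases is invertible. Indeed, identify an idempotent with the basis formed by the three vectors outside its image and its kernel. Then incidence means that two bases are disjoint. So the matrix is the adjacency matrix of the Coxeter graph, whose eigenvalues are $3$, $2$, $-1$ and $-1\pm\sqrt2$ \cite[\S12.3]{BCN89}.

Hence $\|v_e-y'/3\|_2\le C\eta$ for all $e$, with an absolute constant $C$. As $v_1\perp v_2$, we get $\|v_1\|_2\le\|v_1-v_2\|_2\le2C\eta$. All the $v_i$ are conjugate, so $\sqrt\eta=\|y\|_2\le(2Cd+1)\eta$. Thus $\eta=0$ or $\eta\ge(2Cd+1)^{-2}$.
\end{proof}

Now let $g_k\in N_1$. Write $g_k$ as a product of conjugates of the finitely many normal generators of $N_1$ and their inverses. From one partial product $g$ to the next, the number $\tau_k(\alpha_1(g)\cdots\alpha_d(g))$ changes by at most some $\delta_k$, where $\delta_k\to0$. If $|\lambda|<1$, a suitable sequence of partial products would therefore have $|\lambda|=1-\epsilon/2$, contrary to Claim \ref{gap}. So $|\lambda|=1$, and $z_1$ is unitary by Claim \ref{c2}.

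Decompose $\tau_k|_\Delta=\int\chi\,d\mu_k(\chi)$ into characters of $\Delta$. We have just shown that
$$\inf_{g\in N_1}\int|\chi(g)|^2\,d\mu_k(\chi)\longrightarrow1.$$
So, with $\mu_k$-probability tending to $1$, the mean of $|\chi|^2$ on $N_1$ exceeds $1/2$.

This mean equals $\sum t_j^2/d_j^2$, where the sum runs over the matrix summands of the von Neumann algebra generated by $N_1$, with traces $t_j$ and sizes $d_j$. Hence one summand has $d_j=1$ and $t_j>1/2$. Its unit is invariant under $\Delta$, so it is $1$ because $\chi$ is a character. Thus $N_1$ acts by scalars, and $\chi=1$ on $N_2$. The proposition follows.
\end{proof}

\begin{cor}\label{bounded}
Let $\psi$ be a function of conditionally negative type on $N$, invariant under conjugation by $\Gamma$. Then $\psi$ is bounded on $N_2$.
\end{cor}

\begin{proof}
The function $e^{-t\psi}$, extended by zero, is a trace on $\Gamma$. Decompose it into characters. As $t\to0$, most of these characters are close to $1$ on any given finite subset of $N$. By Proposition \ref{uniform}, most are then uniformly close to $1$ on $N_2$. So $e^{-t\psi}\ge1/2$ on $N_2$ for some $t>0$.
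\end{proof}

\section{Property (T) for the fibre product}\label{kazhdan}

For $J\subseteq\{4,\dots,n\}$ put $S_J=\St_{\{1,2,3\}\cup J}(R)$. These groups have property (T). If $|J|\le6$, a permutation moves $\{1,2,3\}\cup J$ into $\{1,\dots,m\}$. So, after a conjugation in $\Gamma$, the homomorphism \eqref{corner} applies to $S_J$. Every Steinberg relation involves at most four indices. Hence compatible homomorphisms on the $S_J$ with $|J|\le4$ define a homomorphism on $\St_n(R)$.

\begin{lem}\label{linear}
Let $\mathcal K$ be a unitary representation of $Q$, and let $b:N\to\mathcal K$ be a $\Gamma$-equivariant homomorphism. Then $b=0$.
\end{lem}

\begin{proof}
Corollary \ref{bounded}, applied to $\|b\|^2$, shows that $b(N_2)=0$. Push $\Gamma$ out along $b$ to an extension $\mathcal E$ of $Q$ by $\mathcal K$. The map $\Gamma\to\mathcal E$ restricts to $b$ on $N$. By \eqref{corner}, the map $S_J\to Q$ lifts to $\mathcal E$ if $|J|\le6$. By property (T), any two lifts are conjugate under $\mathcal K$.

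Fix a lift on $S_\emptyset$, and let $L_J$ be the set of its extensions to lifts on $S_J$. This is a torsor under $\mathcal K^{S_\emptyset}/\mathcal K^{S_J}$. By Lemma \ref{orth}(2), the projections onto the spaces $\mathcal K^{S_{\{j\}}}$ commute, and their joint eigenspaces give decompositions
$$\mathcal K^{S_\emptyset}=\bigoplus_{T\subseteq\{4,\dots,n\}}\mathcal K_T,\qquad\mathcal K^{S_J}=\bigoplus_{T\cap J=\emptyset}\mathcal K_T.$$
Accordingly $L_J=\prod_TL_{J,T}$, compatibly with restriction. Here $L_{J,T}$ is a point if $T\cap J=\emptyset$, and a $\mathcal K_T$-torsor otherwise.

For each $T\ne\emptyset$ choose $t\in T$ and a point of $L_{\{t\},T}$. For $|J|\le4$, take its unique preimage in $L_{J\cup\{t\},T}$ and restrict it to $L_{J,T}$. This gives compatible elements of the $L_J$, and so a lift $\St_n(R)\to\mathcal E$.

We now have two lifts of $\widetilde\Gamma\to Q$ to $\mathcal E$, one through $\Gamma$ and one through $\St_n(R)$. They are conjugate, because $\widetilde\Gamma$ has property (T). The second kills $N$, so $b=0$.
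\end{proof}

The next proposition is the non-linear counterpart of this lemma.

\begin{pro}\label{semifinite}
Let $M$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$, generated by a unitary representation $\rho$ of $\Gamma$. Assume that $\|\rho(g)-1\|_2<\infty$ for $g\in N$, and that $\rho(N)$, acting by left multiplication, fixes no non-zero vector of $L^2(M)$. Then the central projections of finite trace have supremum $1$.
\end{pro}

\begin{proof}
Write $a\equiv b$ if $a-b$ lies in the ideal $M\cap L^2(M)$. Call a unitary representation $\sigma$ of $S_J$ in $M$ a {\bf lift} if $\sigma(g)\equiv\rho(\gamma)$ whenever $g$ and $\gamma$ have the same image in $Q$.

By Corollary \ref{bounded}, $\rho(N_2)$ is bounded in $1+L^2(M)$. So its closed convex hull contains an element $x\equiv1$ with $\rho(N_2)x=x$. If $e\in M$ is the projection onto the vectors fixed by $\rho(N_2)$, then $1-e=(1-e)(1-x)\equiv0$. Thus $\delta\mapsto\rho(\delta)e+1-e$ is a representation of $\Delta/N_2$ congruent to $\rho$. By \eqref{corner}, we can choose a lift $\sigma_J$ for every $J$ with $1\le|J|\le6$.

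For a lift $\sigma$, let $f_\sigma$ be the supremum of the projections of finite trace that commute with $\sigma$, and put $e_\sigma=1-f_\sigma$. Every element of $L^2(M)$ commuting with $\sigma$ is supported under $f_\sigma$. Put $e_J=e_{\sigma_J}$ and $\mathcal H_J=e_JL^2(M)$. We write $j$ for $\{j\}$.

\begin{claim}\label{charts}
For $J\subseteq J'$ there is a unique $S_J$-equivariant isometry $v_{J'J}:\mathcal H_J\to\mathcal H_{J'}$ with $v_{J'J}\in e_{J'}Me_J$ and $v_{J'J}\equiv e_J$. These isometries are compatible with composition. In $\mathcal H_J$, the projections onto the images of the $\mathcal H_j$, $j\in J$, commute and have supremum $e_J$.
\end{claim}

\begin{proof}
Let $\sigma,\sigma'$ be two lifts on $S_J$. By property (T), the closed convex hull of the elements $\sigma'(g)\sigma(g)^*$ in $1+L^2(M)$ contains an intertwiner. Its polar part $v$ is an intertwiner with $v\equiv1$. The projections $1-v^*v$ and $1-vv^*$ are invariant and have finite trace. It follows that $v$ maps $e_\sigma L^2(M)$ isometrically onto $e_{\sigma'}L^2(M)$.

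If $y=ye_\sigma$ is an intertwiner with $y\equiv0$, then $y^*y$ is also supported under $f_\sigma$, so $y=0$. Take $\sigma=\sigma_J$, and let $\sigma'$ be the restriction of $\sigma_{J'}$, so that $e_{\sigma'}\le e_{J'}$. This gives existence and uniqueness, and hence compatibility.

For the last assertion, let $f_T$ be the projection associated with the restriction of $\sigma_J$ to $S_T$, where $T\subseteq J$. It suffices to prove that $f_Tf_{T'}=f$, where $f=f_{T\cup T'}$. The projection $f_T-f$ is a supremum of $S_T$-invariant projections $p$ of finite trace. Similarly $f_{T'}-f$ is a supremum of $S_{T'}$-invariant projections $p'$ of finite trace. Both $p$ and $p'$ are orthogonal in $L^2(M)$ to the $S_{T\cup T'}$-invariant vectors. Lemma \ref{orth}(2), applied to the action by conjugation, gives $\Tr(pp')=0$. Hence $pp'=0$.
\end{proof}

\begin{claim}\label{zero}
All the projections $e_J$ are zero.
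\end{claim}

\begin{proof}
We glue the $\mathcal H_J$ into a representation of $\St_n(R)$. Define a hermitian form on $\bigoplus_{j=4}^n\mathcal H_j$ by pairing $\mathcal H_i$ with $\mathcal H_j$ inside any $\mathcal H_J$ with $i,j\in J$.

Let $q_{ji}$ be the projection of $\mathcal H_j$ onto its intersection with $\mathcal H_i$ inside $\mathcal H_{\{i,j\}}$. Claim \ref{charts}, for sets of three indices, has two consequences. First, the $q_{ji}$ with fixed $j$ commute. Second, a vector of $q_{ji}\mathcal H_j$ equals the corresponding vector of $\mathcal H_i$ modulo the radical of the form.

Put $\mathcal H_j^\circ=\prod_{i<j}(1-q_{ji})\mathcal H_j$. These spaces are orthogonal to each other, and by induction on $j$ they span everything modulo the radical. So the quotient by the radical is the Hilbert space $\mathcal H=\bigoplus\mathcal H_j^\circ$. It receives compatible isometries $\iota_J:\mathcal H_J\to\mathcal H$ of right $M$-modules.

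Let $|J|\le4$. Then $\mathcal H$ is the sum of the images of the spaces $\mathcal H_{J\cup j}$, and $S_J$ acts on each of them. Any two of them embed equivariantly in some $\mathcal H_{J\cup\{i,j\}}$. So these actions preserve all inner products and define a unitary action of $S_J$ on $\mathcal H$. The actions for different $J$ are compatible, and give a representation $\sigma$ of $\St_n(R)$ on $\mathcal H$ by matrices over $M$.

Let $V:\mathcal H\to L^2(M)$ be the sum of the inclusions of the $\mathcal H_j^\circ$. All the identifications made above are congruent to inclusions, so $V\iota_J\equiv e_J$. Hence $V\sigma(g)\equiv\rho(g)V$ for $g\in\widetilde\Gamma$.

As $\widetilde\Gamma$ has property (T), there is an exact intertwiner $V'\equiv V$. Since $\sigma$ kills $N$, the range of $V'$ is fixed by $\rho(N)$. So $V'=0$, and $e_J\equiv0$. But an invariant projection of finite trace lies under $1-e_J$. Thus $e_J=0$.
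\end{proof}

Let $p_j$ be the orthogonal projection of $L^2(M)$ onto the elements commuting with $\sigma_j$. Projections of this kind are limits of averages of conjugations. So they preserve positivity and contract the norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$. If $q$ is a $\sigma_j$-invariant projection of finite trace, then $\Tr(q\,p_jx)=\Tr(qx)$. By Claim \ref{zero}, $p_j$ therefore preserves the trace of positive elements.

Let $1-z$ be the supremum of the central projections of finite trace, and suppose that $z\ne0$. Then $\Tr z=\infty$. So there is a sequence $x=(x_k)$ of positive elements of $zM$ with $\Tr x_k=1$ and $\|x_k\|_\infty\to0$. Write $x\sim x'$ if $\|x_k-x_k'\|_1\to0$. Since $\|x_k\|_2\to0$, the relation $a\equiv b$ implies $axa^*\sim bxb^*$.

Fix $i,j$, and let $p_i',p_j'$ be the projections defined by the restrictions of $\sigma_{\{i,j\}}$ to $S_i$ and $S_j$. They commute by Lemma \ref{orth}(2). If $v\equiv1$ intertwines $\sigma_j$ with the restriction of $\sigma_{\{i,j\}}$, then
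$$p_jx\sim v(p_jx)v^*=p_j'(vxv^*)\sim p_j'x.$$
Hence $p_ip_jx\sim p_jp_ix$ for every sequence $x$ as above.

It follows that $y=p_4p_5\cdots p_nx$ is invariant, up to $\sim$, under every $\sigma_j(S_j)$. The $S_j$ generate $Q$, so $\rho(\gamma)y\rho(\gamma)^*\sim y$ for all $\gamma\in\Gamma$. Also $\Tr y_k=1$. By the Powers--St\o rmer inequality, the $y_k^{1/2}$ are almost invariant unit vectors for the action of $\Gamma$ on $zL^2(M)$ by conjugation. So there is a non-zero invariant vector. A spectral projection of its absolute value is a non-zero central projection of finite trace under $z$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\pi:\Gamma\to Q$ from Theorem \ref{quotient}. The group $Q$ is non-trivial. It is finitely presented by (S2), and has no non-trivial finite quotients by Lemma \ref{orth}(1). So $Q$ is infinite, and $N$ is the normal closure of a finite set. The group $P=\Gamma\times_Q\Gamma$ is generated by the diagonal and $N\times1$, hence is finitely generated.

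By the theorem of Mok, Korevaar--Schoen and Shalom (see \cite{Sh00} and \cite[\S3.2]{BHV08}), it is enough to show that every affine isometric action of $P$ on a Hilbert space has almost fixed points. Fix such an action. The diagonal fixes a point $o$. The function $\psi(g)=\|(g,1)o-o\|^2$ on $N$ is of conditionally negative type and $\Gamma$-invariant. Moreover $\|(g,h)o-o\|^2=\psi(gh^{-1})$ for $(g,h)\in P$.

Let $\tau_t$ be the trace on $\Gamma$ which equals $e^{-t\psi/2}$ on $N$ and $0$ elsewhere. The ideal $I=\ker(\CC[\Gamma]\to\CC[Q])$ is killed by $\tau_0$. So
$$\langle x,y\rangle=\lim_{t\to0^+}t^{-1}\tau_t(y^*x)$$
is a positive semidefinite form on $I$. It is invariant under left and right translations, and satisfies $\langle x,y\rangle=\langle y^*,x^*\rangle$. For $g\in N$ we have $\|g-1\|^2=\psi(g)$. Let $\mathcal L$ be the separated completion of $I$.

The group $\Gamma$ acts on $\mathcal L/\overline{I^2}$ by conjugation, through $Q$. The map sending $g\in N$ to the class of $g-1$ is an equivariant homomorphism. By Lemma \ref{linear} it is zero, so $I^2$ is dense in $\mathcal L$. Thus the image of $I$ in $\mathcal L$ is a Hilbert algebra.

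By \cite[Part I, Chapters 5 and 6]{Di81}, its left von Neumann algebra $M$ has a faithful normal semifinite trace with $L^2(M)=\mathcal L$. Moreover, $M$ is the commutant of the right multiplications. So $M$ is generated by the left translations $\rho(\gamma)$, and $\|\rho(g)-1\|_2^2=\psi(g)$ for $g\in N$. As $I^2$ is dense, $\rho(N)$ fixes no non-zero vector. By Proposition \ref{semifinite}, there are central projections $z_k$ of finite trace increasing to $1$.

Let $P$ act on $1+L^2(M)$ by $(g,h)x=\rho(g)x\rho(h)^*$. The element $(g,h)$ moves the point $1-z_k$ by
$$\|(1-z_k)(\rho(gh^{-1})-1)\|_2\longrightarrow0.$$
Project these points onto the closed real affine span of the orbit of $1$. That span is equivariantly isometric to the closed affine span of $Po$, because distances in both orbits are given by $\psi$. So the original action has almost fixed points.
\end{proof}

\section{Thin subgroups of lattices}\label{lattices}

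\begin{proof}[Proof of Theorem \ref{thin}]
The lattice $L$ is arithmetic \cite{Co92,GS92}. We claim that its commensurator contains an involution $\iota$ whose fixed set $Y$ in the symmetric space is a quaternionic hyperbolic space of dimension at least $2$.

For $\Sp(q,1)$, the lattice comes from a hermitian form over a quaternion algebra, and we take the reflection in a rational positive vector. For $F_4^{-20}$, it comes from an Albert algebra over a number field. Such an algebra consists of the $3\times3$ matrices over an octonion algebra that are hermitian for a diagonal form \cite[Chapter 5]{SV00}. We take the involution induced by the automorphism of order two of the octonion algebra whose fixed algebra is a given quaternion subalgebra.

Let $G$ be a torsion-free subgroup of finite index in $L$ normalized by $\iota$. It is hyperbolic and has property (T). Let $D$ be the stabilizer of $Y$ in $G$. If $g\in G$ and $gY$ meets $Y$, then $\iota g\iota g^{-1}\in G$ fixes a point. So it is trivial, and $gY=Y$. Thus $D\backslash Y$ is a component of the fixed set of an isometry of a closed manifold, and $D$ acts cocompactly on $Y$.

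Hence $D$ is a proper, infinite, quasiconvex and residually finite subgroup with property (T). It is malnormal, because the axis of a non-trivial element of $D\cap gDg^{-1}$ lies in $Y\cap gY$.

Theorem \ref{main} now gives a subgroup $P=\Gamma\times_Q\Gamma$ of $L\times L$ with property (T). Its index is infinite, since $Q$ is infinite. As $\Gamma$ is residually finite, the kernel $N$ of $\Gamma\to Q$ is non-trivial. So $N$ is an infinite normal subgroup of $\Gamma$, and it is Zariski dense by Borel's density theorem. Since $P$ contains $N\times N$, it is thin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pair}]
We keep the notation of the previous proof and of Theorem \ref{quotient}, and argue as in \cite{BL00}. A cocompact lattice in $F_4^{-20}$ has $H_2(\Gamma;\Q)=0$ \cite{VZ84}. The exact sequence $H_2(\Gamma;\Z)\to Z\to H_1(\widetilde\Gamma;\Z)$ then shows that $Z$ is finite.

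The group $S=\St_n(R)$ is finitely presented, has no non-trivial finite quotients, and satisfies $H_2(S;\Z)=0$. Under these conditions the criterion of Platonov and Tavgen' (see \cite[Theorem 5.1]{BG04}) says that
$$\widetilde\Gamma\times_S\widetilde\Gamma\hookrightarrow\widetilde\Gamma\times\widetilde\Gamma$$
induces an isomorphism of profinite completions. The first group maps onto $P$, and the second maps onto $\Gamma\times\Gamma$ with finite kernel. Hence $\widehat P\to\widehat\Gamma\times\widehat\Gamma$ is onto and has finite kernel.

Choose an open subgroup $O$ of $\widehat P$ which meets this kernel trivially. Let $\Lambda=P\cap O$, and let $\Gamma_0$ be the intersection of $\Gamma\times\Gamma$ with the image of $O$. Then $\widehat\Lambda=O$ maps isomorphically onto $\widehat{\Gamma_0}$. The group $\Lambda$ has finite index in $P$. So it has property (T) and infinite index in $\Gamma_0$.
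\end{proof}

\section{Additional questions}

Our construction uses the normal subgroups of rank one lattices, and so it needs two factors.

\begin{Question}
Is there a thin group with property {\rm (T)} whose Zariski closure is simple? Is there one that is Zariski dense in some $\SL_n$?
\end{Question}

We know only that our fibre products are finitely generated.

\begin{Question}
Is there a finitely presented thin group with property {\rm (T)}?
\end{Question}

The subgroup $D$ was essential in Section \ref{characters}. A totally geodesic subspace cannot supply it in the one remaining case.

\begin{Question}
Does Theorem \ref{thin} hold for lattices in $\Sp(2,1)$?
\end{Question}

\end{document}
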